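# Ostwald ripening in extended systems: derivation of mean-field models from the Mullins–Sekerka flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Mullins–Sekerka flow of many nearly round particles at small volume fraction $\phi$, with no constraint on the evolution of their shapes or centers. We prove that the solution continues through all extinctions in a given time interval and follows the Lifshitz–Slyozov–Wagner model. The constants do not depend on the number of particles, so the system may be arbitrarily large at fixed $\phi$. For well-separated particles, the monopole approximation is shown to be accurate to $O(\phi)$. For independent initial sizes, we identify the leading deviation of individual particles from mean-field theory, a Gaussian fluctuation of order $\phi^{1/4}$. The proof adapts a dilute expansion method for particle suspensions to interactions that are screened rather than weak.

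**Contents.**
1. Introduction and main results
2. Preliminary on the single-particle problem
3. Lipschitz estimate on the ambient field
4. Dilute expansion of the particle dynamics
5. Mean-field approximation
6. Conclusion: proof of main results

## 1. Introduction and main results

### 1.1. General overview

In the late stage of a phase separation, large particles of the minority phase grow by diffusion at the expense of small ones, which disappear. This process, Ostwald ripening, is described by the Mullins–Sekerka free boundary problem [MS]. At small volume fraction $\phi$, Lifshitz, Slyozov and Wagner (LSW) proposed to replace it by a transport equation for the distribution of particle sizes [LS, W]. They assumed that the particles stay round, do not move, and interact only through a mean field.

Diffusive interactions have long range. They are cut off only collectively, at the *screening length*, and a region of that size contains about $\phi^{-1/2}$ particles. A macroscopic sample is much larger, so the number $N$ of particles should be allowed to tend to infinity at fixed $\phi$. Earlier rigorous work follows two lines.

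— *Reduced models.* Niethammer [N] derived the LSW model for particles constrained to be spheres, in systems smaller than the screening length. Niethammer and Otto [NO] obtained an inhomogeneous version at the screening length. Niethammer and Velázquez [NV1] treated larger systems and random data, again within a reduced model. Spherical evolution is also imposed in the recent work [EH] on reactive flows.

— *The full free boundary problem.* Alikakos and Fusco [AF] showed that a finite family of small, nearly round particles stays nearly round, and derived the equations for the radii; see also [AFK1]. Building on these equations, Alikakos, Fusco and Karali [AFK2] obtained the two continuum limits above, for systems up to the screening length.

To our knowledge, the validity of the theory for the full free boundary problem in extended systems has remained open. We prove it here with explicit rates and with constants independent of $N$. We also justify, to accuracy $O(\phi)$, the monopole approximation on which simulations and theories of corrections to LSW are based [VG, M, HNO]. Finally, we derive the fluctuations induced by random initial sizes. We know of only formal treatments of such fluctuations, even for the monopole model [M, HNO, NV3].

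Our method comes from Duerinckx's derivation of Doi-type models for suspensions [D]. There, the problem with a single inclusion is solved exactly, and a Lipschitz estimate on the effect of the other inclusions is closed by absorption. Each inclusion is then replaced by its leading multipole, and the dynamics is compared with the mean-field characteristics in a uniform norm. Two obstacles arise in our setting.

— Absorption in [D] requires the total interaction felt by a particle to be small. Here it diverges with the size of the system. We replace smallness by a barrier built from the surviving particles (Lemma 3.2).

— Particles deform, and their curvature blows up at extinction. We use a scale-invariant estimate on the shapes (Proposition 4.1) and a stability estimate that is integrated in time (Proposition 5.2).

Several ingredients have precedents. The linearization about a sphere goes back to [MS], and the stability of shrinking spheres is central to [AF]. Spreading the flux of a small hole over a shell is classical in homogenization [CM]. Screening estimates appear in [NO, NV2]. Our treatment of extinctions is close in spirit to the well-posedness theory of [NP].

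**Remark 1.1.** The results concern a given finite time interval and separated, nearly round particles. We do not treat collisions, the selection of a self-similar profile, or the predicted $O(\phi^{1/2})$ correction to the averaged size distribution.

### 1.2. Free boundary model for Ostwald ripening

**• Scaling.** We work on the torus $\mathbb T=\mathbb R^3/L\mathbb Z^3$ and identify functions on $\mathbb T$ with periodic functions. The unit of length is the screening length. Thus radii are of order $\varepsilon$, the number density is of order $1/\varepsilon$, and the volume fraction is of order
$$\phi:=\varepsilon^2 .$$
The size $L$ may be small or large.

**• Dynamics.** Let $\Gamma$ be the boundary of the particles, $\mathbf n$ its outer normal, $V$ its normal velocity, and $H$ the average of its principal curvatures. The Mullins–Sekerka flow is
$$\Delta u=0\ \text{ in }\mathbb T\setminus\Gamma,\qquad u=\varepsilon H\ \text{ on }\Gamma,\qquad V=\varepsilon^2[\partial_{\mathbf n}u]\ \text{ on }\Gamma, \tag{1.1}$$
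where $[\cdot]$ is the outer trace minus the inner trace.

**• Nearly round particles.** Let $x_1,\dots,x_N$ be the initial centers. We assume that distinct points of $\{x_j\}+L\mathbb Z^3$ are at distance at least $2\ell$, and we set
$$\eta:=\varepsilon/\ell .$$
The boundary $\Gamma_j$ of particle $j$ is parametrized by
$$\Theta_j(\theta)=x_j+\varepsilon\big(X_j+R_j(1+h_j(\theta))\theta\big),\qquad\theta\in\mathbb S^2, \tag{1.2}$$
where $h_j$ is orthogonal to the spherical harmonics of degrees $0$ and $1$. Its volume is written $\frac{4\pi}3\varepsilon^3v_j$. Initially,
$$X_j=0,\qquad v_j=v_j^\circ>0,\qquad \|h_j\|_{H^4}\le\delta .$$

A *strong solution* on $[0,T]$ consists of lifetimes $T_j\in(0,T]\cup\{\infty\}$ and disjoint surfaces (1.2), defined for $t<T_j$, with the following properties.

— On compact intervals before $T_j$, the pair $(X_j,R_j)$ is Lipschitz and $h_j\in L^2(H^{11/2})\cap H^1(H^{5/2})\subset C(H^4)$.

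— Equation (1.1) holds for almost every time, with $\Gamma$ the union of the living surfaces.

— If $T_j<\infty$, then $R_j\to0$ as $t\uparrow T_j$. We set $v_j=0$ from then on.

### 1.3. Monopole and mean-field descriptions

Set $\mathsf q(v,\beta):=(v^{1/3}\beta-1)\mathbf 1_{v>0}$. The *monopole model* replaces the particles by fixed point sinks:
$$\dot v_j^{\rm m}=3q_j,\qquad q_j=\mathsf q(v_j^{\rm m},\beta_j),\qquad \Delta w=4\pi\varepsilon\sum_jq_j\delta_{x_j},\qquad \beta_j=\lim_{x\to x_j}\Big(w(x)+\frac{\varepsilon q_j}{|x-x_j|}\Big), \tag{1.3}$$
with $v_j^{\rm m}(0)=v_j^\circ$.

For the *LSW model*, let $\nu^\circ(x,dv)$ be measures of uniformly bounded mass on a bounded interval $(0,v_{\max}]$. A solution is a bounded function $\bar u(t,x)$, continuous in $x$, such that
$$\partial_t\mathsf v_t(x,v)=3\mathsf q(\mathsf v_t,\bar u),\qquad \mathsf v_0(x,v)=v,\qquad\Delta\bar u=\int\mathsf q(\mathsf v_t(x,v),\bar u)\,\nu^\circ(x,dv). \tag{1.4}$$
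This is the Lagrangian form of the model of [NO].

When $\nu^\circ$ is a probability measure independent of $x$, we recover the *classical* model
$$\bar u(t)=\frac{\nu^\circ(\{\mathsf v_t>0\})}{\int\mathsf v_t^{1/3}\,d\nu^\circ}.$$
By [NP], it has a global solution with $\bar u\in L^\infty_{\rm loc}([0,\infty))$, and $\int\mathsf v_t\,d\nu^\circ$ is conserved.

### 1.4. Main results

Let $G(x)=e^{-|x|}/(4\pi|x|)$, so that $G*=(1-\Delta)^{-1}$. Fix a smooth radial probability density $\zeta$ supported in $\{\frac12<|x|<1\}$. Define the periodic functions
$$\zeta_j:=4\pi\varepsilon\ell^{-3}\zeta\big(\tfrac{\cdot-x_j}\ell\big),\qquad G_j:=G*\zeta_j,\qquad\rho:=\varepsilon\ell^{-3}\sum_j\mathbf 1_{B_\ell(x_j)},$$
and the number
$$\lambda:=\varepsilon\sup\,(|\nabla G|*\rho).$$
If the particles are well separated, meaning $\ell\simeq\varepsilon^{1/3}$, then $\eta\simeq\phi^{1/3}$ and $\lambda\lesssim\phi^{1/2}$.

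Given a solution of (1.4) on $[0,T]$, set $\bar v_j:=\mathsf v_t(x_j,v_j^\circ)$ and $\bar q_j:=\mathsf q(\bar v_j,\bar u(t,x_j))$. We measure how well the initial particles sample $\nu^\circ$ by
$$\omega:=\sup_x\int_0^T|\bar y(t,x)|\,dt,\qquad\bar y:=G*\Delta\bar u-\sum_j\bar q_jG_j. \tag{1.5}$$
For some $K\ge1$, let $S:=\{j:\bar v_j\ge1/K\text{ on }[0,T]\}$ be the set of predicted survivors. We assume
$$|\bar u|\le K,\qquad\bar v_j\le K,\qquad\sum_jG_j\le K,\qquad\sum_{j\in S}G_j\ge\frac1K. \tag{1.6}$$
These conditions involve only the initial data and the limit model.

**Theorem 1.2 (Derivation of the reduced models).** *Given $K$ and $T$, there are $c,C>0$, independent of $N$, $L$ and $\varepsilon$, with the following property. If (1.6) holds and $\eta+\delta+\omega\le c$, then (1.1) has a unique strong solution on $[0,T]$, and (1.3) has a unique solution on $[0,T]$. Moreover $\lambda\le C\eta^{3/2}$, and for all $j$ and $t\le T$,*
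$$\|h_j(t)\|_{H^4}+|X_j(t)|\le C(\delta+\lambda)\qquad\text{if }t<T_j, \tag{1.7}$$
$$|v_j(t)-v_j^{\rm m}(t)|\le C(\delta+\lambda)^2, \tag{1.8}$$
$$|v_j(t)-\bar v_j(t)|\le C(\omega+\eta+\delta^2). \tag{1.9}$$

We apply this to three kinds of data. Set $d:=(4\pi\varepsilon)^{1/3}$ and $n:=\lceil\varepsilon^{-1/12}\rceil$. We say that the centers form a *perturbed lattice* if $L\in nd\,\mathbb N$ and they are obtained by moving each point of $d\mathbb Z^3/L\mathbb Z^3$ by at most $d/4$. The torus is then divided into cubic *blocks* of $n^3$ lattice cells.

**Corollary 1.3.** *Let the initial particles be balls, let $N\ge3$, and set $\mathcal E:=\max_j\sup_{t\le T}|v_j-\bar v_j|$. In each case below, Theorem 1.2 applies once the stated bound on $\mathcal E$ is small enough. In (a) and (b), the centers form a perturbed lattice, $\bar u$ solves the classical model, and constants depend only on $T$ and $\nu^\circ$.*

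(a) Fixed volume fraction. *Suppose that the volumes in each block are the quantiles of $\nu^\circ$ at levels $(i-\frac12)/n^3$, $1\le i\le n^3$, in any order. Then $\mathcal E\lesssim\phi^{1/8}$, however large $N$ is.*

(b) Independent sizes. *Suppose that the $v_j^\circ$ are independent with law $\nu^\circ$. Then, with probability at least $1-1/N$,*
$$\mathcal E\lesssim(\phi^{1/4}+N^{-1/2})\log N.$$

(c) Independent sizes and centers. *Consider a solution of (1.4) for which $|\bar u|$, $\mathsf v_t$ and the mass of $\nu^\circ(x,\cdot)$ are at most $K$, and for which $G*\nu^\circ(\cdot,\{\min_t\mathsf v_t\ge1/K\})\ge1/K$. Let $4\pi\varepsilon N$ be the total mass of $\nu^\circ(x,dv)dx$, and let the pairs $(x_j,v_j^\circ)$ be independent with the normalized law. Then, with probability $1-O((\log N)^{-3})$,*
$$\mathcal E\lesssim\big((N\phi)^{1/3}+N^{-1/2}\big)(\log N)^2.$$

*In (a) and (b), the error (1.8) of the monopole model is $O(\phi)$.*

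Up to logarithms, case (c) covers the whole range $N\phi\ll1$ in which independent balls are disjoint.

The error in (b) comes from fluctuations, which we now describe. With $r_t=\mathsf v_t(v)^{1/3}$, define
$$\mathcal A_vZ(t):=r_tZ(t)+\int_0^tk_v(t,s)Z(s)\,ds,\qquad k_v(t,s):=\frac{\mathbf 1_{r_t>0}}{r_s^2}\exp\Big(\int_s^t\frac{\bar u}{r^2}\Big),$$
and $\bar{\mathcal A}:=\int\mathcal A_v\,\nu^\circ(dv)$. Let $Z(t,x)$ solve the linear equation
$$(-\Delta+\bar{\mathcal A})Z=-\tfrac13\sum_j(\bar v_j-v_j^\circ)\zeta_j. \tag{1.10}$$

**Theorem 1.4 (Fluctuations).** *In case (b), assume that $\nu^\circ$ has a bounded density, that $L\ge1$, and that $N\le\phi^{-a}$ for a fixed $a$. For small $\phi$, with probability $1-O(1/N)$,*
$$\big|v_j(t)-\bar v_j(t)-3\mathcal A_{v_j^\circ}Z(t,x_j)\big|\lesssim_a\phi^{5/16}|\log\phi|^2$$
*for all $j$ and $t\le T$ such that $v_j(t),\bar v_j(t)>0$. Moreover $\sup_{t,x}\operatorname{Var}Z(t,x)\simeq\phi^{1/2}$. For fixed $(t,x,v)$, the law of $\mathcal A_vZ(t,x)$ is within $O(\phi^{1/3})$ of a centered Gaussian in the $1$-Wasserstein distance.*

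### Notation

- Implicit constants depend only on $K$, $T$ and $\zeta$, and $\eta$ is always assumed small in terms of these. For the classical model, constants may also depend on $\nu^\circ$.
- The operator $\mathsf D$ multiplies spherical harmonics of degree $l$ by $l$, and $\Pi$ projects onto degrees $0$ and $1$. We write $\|f\|_s:=\|(1+\mathsf D)^sf\|_{L^2(\mathbb S^2)}$, and $\langle f\rangle$ for the average over $\mathbb S^2$.
- We set $G_{\rm N}(x):=1/(4\pi|x|)$, $\zeta^\ell:=\ell^{-3}\zeta(\cdot/\ell)$ and $c_\zeta:=\int\zeta(x)|x|^{-1}dx\in[1,2]$.

## 2. Preliminary on the single-particle problem

Let $H_h(\theta)$ be the mean curvature of $\Sigma_h:=\{(1+h(\theta))\theta\}$. Its normal and area element are
$$\mathbf n=J_h^{-1}\Big(\theta-\frac{\nabla h}{1+h}\Big),\qquad dS=(1+h)^2J_h\,d\theta,\qquad J_h:=\Big(1+\frac{|\nabla h|^2}{(1+h)^2}\Big)^{1/2}.$$
Given $f$ on $\mathbb S^2$, let $w$ be the decaying function that is harmonic in $\mathbb R^3\setminus\Sigma_h$ and satisfies $w((1+h)\theta)=f(\theta)$. Define
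$$\mathcal N_hf:=-J_h[\partial_{\mathbf n}w],\qquad\mathcal L:=\tfrac12(2\mathsf D+1)(\mathsf D-1)(\mathsf D+2),\qquad\mathcal M(h):=\mathcal N_h(H_h-1)-\mathcal Lh.$$
On degrees $l\ge2$ we have $\mathcal L\ge\frac13(1+\mathsf D)^3$. The following facts are standard, and we include a proof in the spaces that we need.

**Lemma 2.1.** *On a small ball of $H^4$, the map $h\mapsto\mathcal N_h$ is analytic with values in the bounded operators $H^{s+1}\to H^s$, for $s=\frac12$ and $s=\frac52$. We have $\mathcal N_0=2\mathsf D+1$. The map $\mathcal M:H^4\to H^{1/2}$ is smooth, and*
$$\|\mathcal N_h1-1-(\mathsf D-1)h\|_{5/2}+\|\mathcal M(h)\|_{1/2}\lesssim\|h\|_4^2, \tag{2.1}$$
$$\|\mathcal M(h)-\mathcal M(h')\|_{5/2}\lesssim(\|h\|_4+\|h'\|_4)\|h-h'\|_{11/2}+(\|h\|_{11/2}+\|h'\|_{11/2})\|h-h'\|_4. \tag{2.2}$$

*Proof.* Extend $h$ linearly to a function $\tilde h\in H^4(\mathbb R^3)$ supported near $\mathbb S^2$, and pull $w$ back by $x\mapsto(1+\tilde h(x))x$. Inside and outside the unit sphere, the resulting function solves
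$$\Delta\tilde w=-\operatorname{div}((A_h-\mathrm{Id})\nabla\tilde w),\qquad\tilde w|_{\mathbb S^2}=f.$$
Here $A_h-\mathrm{Id}\in H^3$ has compact support, is analytic in $h$, and vanishes at $h=0$.

For $k=1,3$, multiplication by an $H^3$ function is bounded on $H^k$. By elliptic regularity and a Neumann series, the map $f\in H^{k+1/2}\mapsto\nabla\tilde w\in H^k$ is analytic in $h$, on each side of the sphere. Since $(1+h)^2\mathcal N_hf=-[\theta\cdot A_h\nabla\tilde w]$, the analyticity of $\mathcal N_h$ follows.

The harmonic functions $|x|^lY_l$ and $|x|^{-l-1}Y_l$ give $\mathcal N_0$. If $f=1$ and $h$ has degree $l$, then $w=1$ inside, and $w=|x|^{-1}+|x|^{-l-1}h$ outside to first order in $h$. Hence $\mathcal N_h1=1+(l-1)h$ to first order.

The curvature has the form $\mathsf a(h,\nabla h):\nabla^2h+\mathsf b(h,\nabla h)$ with smooth coefficients, and
$$H_h=1+\tfrac12(\mathsf D-1)(\mathsf D+2)h+\mathcal H(h),$$
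where $\mathcal H$ vanishes to second order at $0$. Since $H^2(\mathbb S^2)$ is an algebra, $\mathcal H:H^4\to H^2$ is smooth. The tame product and composition estimates, with $H^4\subset C^2$, bound $\|\mathcal H(h)-\mathcal H(h')\|_{7/2}$ by the right-hand side of (2.2). We conclude by writing
$$\mathcal M(h)=\tfrac12(\mathcal N_h-\mathcal N_0)(\mathsf D-1)(\mathsf D+2)h+\mathcal N_h\mathcal H(h).\qquad\square$$

We next isolate one particle in (1.1). Suppose that every living particle lies in its ball $B_{\ell/4}(x_j)$. With $\sigma:=[\partial_{\mathbf n}u]$, define its own field and its *ambient field* by
$$\psi_j:=\int_{\Gamma_j}G_{\rm N}(\cdot-x')\sigma(x')\,dS(x'),\qquad b_j:=u+\psi_j.$$
For an extinct particle we set $\psi_j=0$. The function $b_j$ is harmonic in $B_\ell(x_j)$.

On $\Gamma_j$ we have $\psi_j=b_j-H_{h_j}/R_j$. By scaling,
$$\sigma\,dS=\varepsilon(1+h_j)^2F_j\,d\theta,\qquad F_j:=\mathcal N_{h_j}\big(R_j\,b_j\circ\Theta_j-H_{h_j}\big). \tag{2.3}$$
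Dropping the index $j$, the law $V=\varepsilon^2\sigma$ becomes
$$R^3\dot h+R^2\dot R(1+h)+R^2\dot X\cdot\Big(\theta-\frac{\nabla h}{1+h}\Big)=F. \tag{2.4}$$
In particular,
$$\dot v_j=3q_j,\qquad q_j:=\frac1{4\pi\varepsilon}\int_{\Gamma_j}\sigma\,dS=\langle(1+h_j)^2F_j\rangle, \tag{2.5}$$
with $q_j=0$ after extinction.

**Lemma 2.2.** *Let $R\le4K$ and $|X|\le1$, and let $\|h\|_4$ be small. Assume that $|b_j|+\frac\varepsilon\lambda|\nabla b_j|\le M$ on $B_{\ell/2}(x_j)$, and set $\hat q:=Rb_j(x_j+\varepsilon X)-1$. Then*
$$F=\hat q\,\big(1+(\mathsf D-1)h\big)-\mathcal Lh+R^2g+F',$$
*where $\langle g\rangle=0$, $\|g\|_{5/2}\lesssim M\lambda$, and*
$$\|F'\|_{1/2}\lesssim(1+M)\|h\|_4(\|h\|_4+R^2\lambda),\qquad\|F'\|_{5/2}\lesssim(1+M)\|h\|_4(\|h\|_{11/2}+R^2\lambda).$$

*Proof.* Write $b_j(x_j+\varepsilon X+\varepsilon Rz)=b_j(x_j+\varepsilon X)+R\varphi(z)$. On $B_3$, the function $\varphi$ is harmonic, with $\varphi(0)=0$ and $|\nabla\varphi|\le M\lambda$. Thus each of its derivatives is $O(M\lambda)$ on $B_2$. For $\varphi_h(\theta):=\varphi((1+h)\theta)$, we obtain
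$$\|\varphi_h\|_4\lesssim M\lambda,\qquad\|\varphi_h-\varphi_0\|_4\lesssim M\lambda\|h\|_4.$$
The mean value property gives $\langle\varphi_0\rangle=0$. Now
$$F=\hat q\,\mathcal N_h1-\mathcal Lh-\mathcal M(h)+R^2\mathcal N_h\varphi_h,$$
and Lemma 2.1 gives the claim with $g=\mathcal N_0\varphi_0$. $\square$

These estimates are uniform as $R\downarrow0$.

## 3. Lipschitz estimate on the ambient field

We assume (1.6) from now on.

**Lemma 3.1.** *We have $\ell^2\lesssim\eta$, $G*\rho\lesssim1$, and $\varepsilon\lesssim\lambda\lesssim\eta^{3/2}$.*

*Proof.* Since $\sum_j\zeta_j\lesssim\rho\le\eta\ell^{-2}$ and $\int G=1$, the last condition in (1.6) gives $\ell^2\lesssim\eta$. Together with $|\nabla G|=(1+|x|^{-1})G\ge G$, it also gives $\lambda\gtrsim\varepsilon$.

For $\ell\le1$, both $G*\zeta^\ell$ and $\ell^{-3}G*\mathbf 1_{B_\ell}$ are comparable to $e^{-|x|}/(|x|+\ell)$. Hence $G*\rho\lesssim\sum_jG_j\le K$. Splitting the convolution at radius $s$ then yields
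$$|\nabla G|*\rho\lesssim s\eta\ell^{-2}+1+s^{-1}.$$
The choice $s=\ell\eta^{-1/2}\lesssim1$ gives $\lambda\lesssim\eta^{3/2}$. $\square$

The next lemma replaces the smallness of interactions. Let $[\![f]\!]$ denote either $|f|$ at a fixed time or $\int_0^t|f|\,ds$.

**Lemma 3.2 (Screening).** *Consider bounded time-dependent functions $z,y$ on $\mathbb T$ and numbers $p_j,\gamma_j,r_j,s_j,y_j$ such that*
$$\Delta z=\sum_jp_j\zeta_j+y,\qquad\gamma_j=z(x_j)+c_\zeta\eta p_j+y_j,\qquad p_j=r_j\gamma_j+s_j.$$
*Assume that $0\le r_j\le2K$ for all $j$, and that $r_j\ge\frac1{2K}$ for $j\in S$. If $[\![y(x)]\!],[\![y_j]\!],[\![s_j]\!]\le A$ for all $x$ and $j$, then*
$$[\![z(x)]\!]+\tfrac\varepsilon\lambda[\![\nabla z(x)]\!]+[\![\gamma_j]\!]+[\![p_j]\!]\lesssim A.$$

*Proof.* Set $Y(x):=[\![z(x)]\!]$, $m:=\sup Y$ and $\rho_S:=\sum_{j\in S}\zeta_j$.

*Step 1. Reduction to a differential inequality.* The two algebraic relations give $[\![p_j]\!]+[\![\gamma_j]\!]\lesssim m+A$. From $z=G*(z-\Delta z)$ and Lemma 3.1,
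$$[\![\nabla z(x)]\!]\lesssim\tfrac\lambda\varepsilon(m+A).$$
It therefore suffices to prove $m\lesssim A$.

Since $\ell\lambda/\varepsilon\lesssim\sqrt\eta$, we have for $x\in B_\ell(x_j)$
$$[\![p_j-r_jz(x)]\!]\lesssim A+\sqrt\eta\,m.$$
Apply Kato's inequality $\Delta|z|\ge\operatorname{sgn}(z)\Delta z$, use $\sum_jr_j\zeta_j\ge\rho_S/(2K)$, and integrate in time if needed. This gives
$$-\Delta Y+\tfrac1{2K}\rho_SY\le C(A+\sqrt\eta\,m)(1+\rho). \tag{3.1}$$

*Step 2. A barrier.* Let $\Psi_0:=G*(1+\rho-\Lambda\rho_S)$. By (1.6) and Lemma 3.1, we can choose $\Lambda\simeq1$ such that $-C\le\Psi_0\le0$. Then
$$-\Delta\Psi_0=1+\rho-\Lambda\rho_S-\Psi_0\ge1+\rho-\Lambda\rho_S.$$
Hence $\Psi:=\Psi_0+\|\Psi_0\|_\infty+2K\Lambda$ satisfies $0\le\Psi\lesssim1$ and
$$-\Delta\Psi+\tfrac1{2K}\rho_S\Psi\ge1+\rho.$$

Subtract $C(A+\sqrt\eta\,m)$ times this inequality from (3.1), and test with the positive part of $Y-C(A+\sqrt\eta\,m)\Psi$. Since $\rho_S\not\equiv0$, this positive part vanishes. Thus $m\lesssim A+\sqrt\eta\,m$, and the last term can be absorbed. $\square$

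We call a configuration *admissible* at time $t$ if
$$|v_j-\bar v_j(t)|\le\tfrac1{2K}\quad\text{for all }j,\qquad\|h_j\|_4+|X_j|\le c_1\quad\text{for all living }j.$$
Here $c_1$ is a small constant depending on $K$. The numbers $r_j=v_j^{1/3}$ then satisfy the assumptions of Lemma 3.2, and $R_j\le4K$. We set
$$\vartheta:=\lambda+\max_{j\text{ living}}(\|h_j\|_4+|X_j|).$$

**Proposition 3.3.** *For an admissible configuration and all $j$,*
$$|b_j|+\tfrac\varepsilon\lambda|\nabla b_j|\le M_0\quad\text{on }B_{\ell/2}(x_j), \tag{3.2}$$
*where $M_0\ge K$ depends only on $K$ and $\zeta$. Moreover, with $\beta_j:=b_j(x_j)$, there is a function $W$ with $|W|\lesssim1$ such that*
$$q_j=\mathsf q(v_j,\beta_j)+f_j,\qquad\Delta W=\sum_jq_j\zeta_j+y,\qquad\beta_j=W(x_j)+c_\zeta\eta q_j-y(x_j), \tag{3.3}$$
*where $|f_j|\lesssim\vartheta^2\mathbf 1_{v_j>0}$ and $|y|\lesssim\vartheta^2$.*

*Proof.* Let $M<\infty$ be the supremum of the left-hand side of (3.2) over all the balls. We first prove (3.3) with an additional factor $1+M$ in the errors.

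*Step 1. The flux of one particle.* Lemma 2.2 and $\langle h_j\rangle=0$ give
$$|q_j-\hat q_j|\lesssim(1+M)\vartheta^2,\qquad\|(1+h_j)^2F_j-q_j\|_{L^1}\lesssim(1+M)\vartheta. \tag{3.4}$$
Also $R_j=v_j^{1/3}(1+O(\vartheta^2))$ and $|b_j(x_j+\varepsilon X_j)-\beta_j|\le M\lambda|X_j|$. Hence $|f_j|\lesssim(1+M)\vartheta^2$.

*Step 2. Monopole approximation.* Set $\psi_j':=\psi_j-4\pi\varepsilon q_jG_{\rm N}(\cdot-x_j)$. Outside $B_{\ell/4}(x_j)$, Newton's theorem identifies the subtracted term with the potential of the measure $\varepsilon q_j\,d\theta$ placed at the points $x_j+\varepsilon R_j\theta$.

Compare this measure with (2.3). The two have the same mass, their densities differ as in (3.4), and corresponding points are $O(\varepsilon\vartheta)$ apart. All these points lie within $O(\varepsilon)$ of $x_j$. Therefore
$$|\psi_j'|+\ell|\nabla\psi_j'|\lesssim(1+M)\vartheta\eta^2\qquad\text{for }|x-x_j|\ge\ell/2. \tag{3.5}$$

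Let $\chi_j$ be a standard cutoff equal to $1$ on $B_{\ell/2}(x_j)$ and supported in $B_\ell(x_j)$. The function $\Phi:=G_{\rm N}-G_{\rm N}*\zeta^\ell$ is supported in $B_\ell$, and it equals $G_{\rm N}-c_\zeta/(4\pi\ell)$ on $B_{\ell/2}$. Define
$$U:=u+\sum_j\big(4\pi\varepsilon q_j\Phi(\cdot-x_j)+\chi_j\psi_j'\big).$$
Then $U=b_j-c_\zeta\eta q_j$ on $B_{\ell/2}(x_j)$, and
$$\Delta U=\sum_jq_j\zeta_j+E,\qquad E:=\sum_j(2\nabla\chi_j\cdot\nabla\psi_j'+\psi_j'\Delta\chi_j).$$

By (3.5), $|E|\lesssim(1+M)\vartheta\eta\rho$. Since $\psi_j'$ has no net flux, $E$ has mean zero on each ball $B_\ell(x_j)$. Set $y:=G*E$. The $L^1$ Poincaré inequality for $G(x-\cdot)$ on these balls gives
$$|y|\lesssim(1+M)\vartheta\eta\ell\,|\nabla G|*\rho\le(1+M)\vartheta\lambda.$$
Directly, we also have $\frac\varepsilon\lambda|\nabla y|\lesssim(1+M)\vartheta\eta$. As $\Delta y=y-E$, the function $W:=U+y$ satisfies (3.3).

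*Step 3. Absorption.* Apply Lemma 3.2 at fixed time with $z=W$, $p_j=q_j$, $\gamma_j=\beta_j$ and $s_j=f_j-\mathbf 1_{v_j>0}$. We obtain
$$|W|+\tfrac\varepsilon\lambda|\nabla W|+|q_j|\lesssim1+(1+M)\vartheta^2.$$
Since $b_j=W-y+c_\zeta\eta q_j$ on $B_{\ell/2}(x_j)$, this yields $M\lesssim1+(1+M)\vartheta$. For $c_1$ and $\eta$ small, we conclude that $M\lesssim1$. $\square$

## 4. Dilute expansion of the particle dynamics

We now control the shapes and centers up to extinction. This bounds the errors in (3.3) in terms of the initial data.

**Proposition 4.1.** *Consider a strong solution that is admissible on $[0,t]$, with $t\le T$. For $\tau\le t$ and $\tau<T_j$,*
$$\|h_j(\tau)\|_4^2+|X_j(\tau)|^2+\int_0^\tau R_j^{-3}\|h_j\|_{11/2}^2\lesssim(\delta+\lambda)^2. \tag{4.1}$$
*In particular, (3.3) holds on $[0,t]$ with $|f_j|+|y|\lesssim(\delta+\lambda)^2$.*

*Proof.* We drop the index $j$ and use Lemma 2.2 with $M=M_0$.

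*Step 1. Radius and center.* Set $\alpha:=R^2\dot R-\hat q$ and $\mathbf c:=R^2\dot X$. Applying $\Pi$ to (2.4) gives
$$\alpha+\mathbf c\cdot\theta=\Pi\Big(R^2g+F'+\frac{\mathbf c\cdot\nabla h}{1+h}\Big).$$
After absorbing the last term, we find
$$|\alpha|+|\mathbf c|\lesssim R^2\lambda+\|h\|_4^2. \tag{4.2}$$

*Step 2. Shape.* Applying $1-\Pi$ to (2.4) gives
$$R^3\dot h+\mathcal Lh-\hat q(\mathsf D-2)h=F'':=(1-\Pi)\Big(R^2g+F'+\frac{\mathbf c\cdot\nabla h}{1+h}\Big)-\alpha h. \tag{4.3}$$
By Lemma 2.2 and (4.2), $\|F''\|_{5/2}\lesssim\|h\|_4\|h\|_{11/2}+R^2\lambda$.

Only degrees $l\ge2$ occur in $h$, and on these $\mathsf D-2\ge0$. The $H^4$ scalar product of (4.3) with $h$ thus yields
$$\tfrac12R^3\frac d{dt}\|h\|_4^2+\tfrac13\|h\|_{11/2}^2\le\hat q_+\|h\|_{9/2}^2+Cc_1\|h\|_{11/2}^2+CR^2\lambda\|h\|_{11/2}.$$
The coefficient $\hat q_+$ is bounded, and it vanishes when $R\le1/M_0$. By interpolation,
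$$\hat q_+\|h\|_{9/2}^2\le\tfrac1{12}\|h\|_{11/2}^2+CR^3\|h\|_4^2.$$
For $c_1$ small, we deduce
$$\frac d{dt}\|h\|_4^2+\tfrac14R^{-3}\|h\|_{11/2}^2\lesssim\|h\|_4^2+\lambda^2.$$
Gronwall's inequality gives the bounds on $h$ in (4.1).

Finally, (4.2) implies $|\dot X|\lesssim\lambda+R^{-3}\|h\|_{11/2}^2$. Integrating gives the bound on $X$. $\square$

## 5. Mean-field approximation

All three models can be written as perturbations of the same system. A *trajectory* on $[0,t]$, with $t\le T$, consists of Lipschitz functions $0\le v_j\le2K$ with $v_j(0)=v_j^\circ$, together with bounded quantities satisfying
$$\dot v_j=3q_j,\qquad q_j=\mathsf q(v_j,\beta_j)+f_j,\qquad\Delta W=\sum_jq_j\zeta_j+y,\qquad\beta_j=W(x_j)+c_\zeta\eta q_j+y_j, \tag{5.1}$$
where $|\beta_j|\le M_0$ and $|f_j|\le\frac14\mathbf 1_{v_j>0}$. Its *defect* is
$$D:=\sup_{x,j}\int_0^t\big(|f_j|+|y(x)|+|y_j|\big).$$

An admissible strong solution is a trajectory with $D\lesssim(\delta+\lambda)^2$, by Propositions 3.3 and 4.1. The LSW characteristics form a trajectory with $D\lesssim\omega+\eta$. Indeed, take $\bar\beta_j=\bar u(x_j)$ and $\bar W=\bar u+\bar y$. Then (1.5) gives
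$$\Delta\bar W=\sum_j\bar q_j\zeta_j+\bar y,\qquad\bar\beta_j=\bar W(x_j)-\bar y(x_j).$$

Consider two trajectories, the second marked by primes. Write $r_j=v_j^{1/3}$, and set
$$P(\tau):=\max_j\int_0^\tau|\beta_j-\beta_j'|,\qquad\mathcal IP(\tau):=\int_0^\tau(\tau-s)^{-2/3}P(s)\,ds.$$
Both functions are nondecreasing.

The flux of a particle jumps at its extinction, so we must control the mismatch of the lifetimes. This is possible because a particle close to extinction responds only weakly to its ambient field.

**Lemma 5.1.** *For all $j$ and $\tau\le t$,*
$$|v_j-v_j'|(\tau)\lesssim D+D'+P(\tau),$$
$$\int_0^\tau\big(|r_j-r_j'|+|\mathbf 1_{v_j>0}-\mathbf 1_{v_j'>0}|\big)\lesssim D+D'+\mathcal IP(\tau).$$

*Proof.* We drop the index $j$. If $0<r\le1/(4M_0)$, then $\dot v\le-\frac32$ until extinction. Hence, if the particle is alive on $[0,\tau)$,
$$r(s)^3\gtrsim\tau-s\qquad\text{for }s<\tau. \tag{5.2}$$
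Let $t_*$ be the minimum of $\tau$ and the two extinction times.

*Step 1. Before $t_*$.* We have $|r-r'|\le|v-v'|/r^2$, and therefore
$$\frac d{ds}|v-v'|\le3M_0r^{-2}|v-v'|+3\min(r,r')|\beta-\beta'|+3|f-f'|.$$
By (5.2), $\int_0^{t_*}r^{-2}\lesssim1$. Thus, for $s\le t_*$,
$$|v-v'|(s)\lesssim D+D'+\int_0^s\min(r,r')|\beta-\beta'|\lesssim D+D'+P(s). \tag{5.3}$$
Using (5.2) again,
$$\int_0^{t_*}|r-r'|\lesssim D+D'+\mathcal IP(t_*).$$

*Step 2. After $t_*$.* Suppose that $t_*<\tau$. The volumes are Lipschitz and one of them vanishes at $t_*$, so $\min(r,r')(s)\lesssim(t_*-s)^{1/3}$. The first inequality in (5.3) and Fubini's theorem give
$$m:=|v-v'|(t_*)\lesssim D+D'+\mathcal IP(t_*).$$

If $m\le(4M_0)^{-3}$, the remaining particle shrinks and vanishes within time $2m/3$. All contributions from $[t_*,\tau]$ are then $O(m)$. Otherwise $m\gtrsim1$, and the same conclusion is trivial. Since $\mathcal IP\lesssim P$, both claims follow. $\square$

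**Proposition 5.2 (Stability).** *Assume that the first trajectory satisfies $v_j\ge\frac1{2K}$ for $j\in S$. Then, for all $j$ and $x$,*
$$\sup_{[0,t]}|v_j-v_j'|+\int_0^t\Big(|\beta_j-\beta_j'|+|\mathbf 1_{v_j>0}-\mathbf 1_{v_j'>0}|+|W-W'|(x)+\tfrac\varepsilon\lambda|\nabla(W-W')|(x)\Big)\lesssim D+D'.$$

*Proof.* Write $q_j-q_j'=r_j(\beta_j-\beta_j')+s_j$, where
$$s_j=(r_j-r_j')\beta_j'-(\mathbf 1_{v_j>0}-\mathbf 1_{v_j'>0})+f_j-f_j'.$$
Apply Lemma 3.2 on $[0,\tau]$ to $z=W-W'$. By Lemma 5.1, we may take $A=C(D+D'+\mathcal IP(\tau))$. Hence
$$P\lesssim D+D'+\mathcal IP.$$
For the weighted norm $\sup_\tau e^{-\Lambda\tau}|P(\tau)|$, the operator $\mathcal I$ has norm $O(\Lambda^{-1/3})$. Taking $\Lambda$ large gives $P\lesssim D+D'$. The remaining bounds follow from Lemmas 3.2 and 5.1. $\square$

## 6. Conclusion: proof of main results

### 6.1. Local well-posedness

Local well-posedness of the Mullins–Sekerka flow is classical; see [ES]. In our setting it has a short direct proof.

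**Lemma 6.1.** *An admissible configuration generates a unique strong solution for a short time, which may depend on the configuration.*

*Proof.* Let $Q=(X_j,R_j,h_j)_j$ collect the living particles, with the $H^4$ norm on the shapes. Pull the Dirichlet problem for $u$ back to a fixed geometry, using diffeomorphisms equal to the identity outside the balls $B_{\ell/4}(x_j)$. Its solution in $H^1(\mathbb T)$ depends smoothly on $Q$. Green's formula recovers $b_j$ from the Cauchy data of $u$ on $\partial B_{3\ell/4}(x_j)$, so $b_j$ depends smoothly on $Q$ as well.

It follows that $F_j+\mathcal Lh_j+\mathcal M(h_j)$ is a locally Lipschitz function of $Q$ with values in $H^{5/2}$. The projection of (2.4) by $\Pi$ expresses $(\dot X_j,\dot R_j)$ as a locally Lipschitz function of $Q$. With $R_{j,0}$ the starting radius, the remaining equation reads
$$R_{j,0}^3\dot h_j+\mathcal Lh_j=\mathcal R_j(Q).$$
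By (2.2), near the starting configuration,
$$\|\mathcal R_j(Q)-\mathcal R_j(Q')\|_{5/2}\le C_0c_1\|h_j-h_j'\|_{11/2}+C'\big(1+\|h_j\|_{11/2}+\|h_j'\|_{11/2}\big)\|Q-Q'\|.$$
Here $C_0$ is absolute, while $C'$ depends on the configuration.

For zero initial data, the linear equation satisfies
$$R_{j,0}^{3/2}\|h_j\|_{L^\infty H^4}+\|h_j\|_{L^2H^{11/2}}\le C_0\|\mathcal R_j\|_{L^2H^{5/2}}.$$
Use this norm for the shapes and the uniform norm for $(X_j,R_j)$. Consider a ball of radius $\varrho$ about the free linear evolution on $[0,\tau]$. The $L^2H^{11/2}$ norm of that evolution tends to $0$ with $\tau$.

The Picard map therefore has Lipschitz constant at most $C_0^2c_1+O(\varrho)+o_{\tau\to0}(1)$, and it moves the center of the ball by $o_{\tau\to0}(1)$. It is a contraction of the ball when $c_1$, $\varrho$ and $\tau$ are small. Every strong solution lies in this ball for a short time, which gives uniqueness. $\square$

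### 6.2. Proof of Theorem 1.2

*Step 1. The free boundary problem.* Let $t^*\le T$ be the supremum of the times up to which an admissible strong solution exists. By Lemma 6.1, $t^*>0$. On $[0,t^*)$, Proposition 4.1 gives (1.7), and Proposition 5.2, applied with the LSW trajectory, gives (1.9). For $c$ small, the admissibility conditions thus hold with a factor $2$ to spare.

The volumes are Lipschitz, so they have limits at $t^*$. Particles with limit zero become extinct at $t^*$. For any other living particle, $R_j$ is bounded below. Then (4.1)–(4.3) show that $(X_j,R_j)$ is Lipschitz and that $h_j\in L^2(H^{11/2})\cap H^1(H^{5/2})$ up to $t^*$. Hence $h_j$ converges in $H^4$.

The limit configuration is strictly admissible. If $t^*<T$, Lemma 6.1 extends the admissible solution, which is a contradiction. So the solution exists on $[0,T]$. Uniqueness follows from Lemma 6.1, applied between the finitely many extinction times.

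*Step 2. The monopole model.* In terms of $W:=w+4\pi\varepsilon\sum_jq_j\Phi(\cdot-x_j)$, system (1.3) is exactly (5.1) with $f_j=y=y_j=0$. For given volumes, it is a square linear system. Its unknowns are the living $q_j$ and the mean of $w$, and its equations include $\sum_jq_j=0$.

As long as $|v_j^{\rm m}-\bar v_j|\le\frac1{2K}$, Lemma 3.2 shows that this system is injective, hence uniquely solvable. The same lemma gives $|\beta_j|\le M_0$, after increasing $M_0$ if needed. The differential equation is therefore locally Lipschitz between extinctions. Comparing with the LSW trajectory as in Step 1 extends its solution to $[0,T]$.

This solution is a trajectory with zero defect. Proposition 5.2, applied to it and to the strong solution, gives (1.8). The bound on $\lambda$ is in Lemma 3.1. $\square$

### 6.3. Proof of Corollary 1.3

*Step 1. Preliminaries.* For the classical model, $\bar u$ and $\mathsf v_t$ are bounded on $[0,T]$, and $\mathsf v_t$ is nondecreasing in $v$. By conservation of volume, $\mathsf v_T$ is bounded below on a set of positive $\nu^\circ$ measure. Small volumes can only decrease. Hence, for $K$ large, the interval $I:=\{v:\min_t\mathsf v_t(v)\ge1/K\}$ satisfies $\nu^\circ(I)\ge2/K$.

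For a perturbed lattice we take $\ell=d/4$. Then $\rho\lesssim1$, $\lambda\lesssim\varepsilon$ and $\eta\simeq\varepsilon^{2/3}$. Each $\zeta_j$ has mass $d^3$ and is supported in its own lattice cell.

Blocks have side $nd\simeq\varepsilon^{1/4}$. Since $\nabla G\in L^1$, the $L^1$ Poincaré inequality shows that
$$|G*f|\lesssim A+\varepsilon^{1/4}\|f\|_\infty\quad\text{if all block averages of $f$ are at most $A$ in modulus.} \tag{6.1}$$
In particular, $\sum_jG_j=1+O(\varepsilon^{1/4})$.

*Step 2. Case (a).* The functions $\mathbf 1_I$ and $\mathsf q(\mathsf v_t(\cdot),\bar u(t))$ have bounded variation, uniformly in $t$. Their integrals against $\nu^\circ$ are $\nu^\circ(I)$ and $0$. Their averages over the quantiles differ from these integrals by $O(n^{-3})=O(\varepsilon^{1/4})$. By (6.1),
$$\sum_{j\in S}G_j=\nu^\circ(I)+O(\varepsilon^{1/4}),\qquad\omega\lesssim\varepsilon^{1/4}=\phi^{1/8}.$$
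Theorem 1.2 applies.

*Step 3. Cases (b) and (c).* In both cases $L^3\simeq\varepsilon N$. In (c), take $\ell=LN^{-2/3}/\log N$. Separation then fails with probability $O(N^2\ell^3/L^3)=O((\log N)^{-3})$, and $\eta\simeq(N\phi)^{1/3}\log N$.

Let $G_{\rm per}$ be the periodization of $G$. Its Fourier series gives $\|G_{\rm per}\|_{L^2(\mathbb T)}^2\lesssim1+L^{-3}$. By the Cauchy–Schwarz inequality and $\mathbb E\sum_j\zeta_j\lesssim1$,
$$\sum_j\mathbb E\,G_j(x)^2\lesssim\varepsilon\|G_{\rm per}\|_{L^2(\mathbb T)}^2\lesssim\varepsilon+N^{-1}.$$
Summing over periodic images also gives $G_j+\ell|\nabla G_j|\lesssim\eta+N^{-1}$.

Let $a_j$ be uniformly bounded functions of $(x_j,v_j^\circ)$. For $p\ge2$, Bernstein's inequality gives
$$\Big\|\sum_j\big(a_jG_j(x)-\mathbb E[a_jG_j(x)]\big)\Big\|_{L^p(\mathbb P)}\lesssim\sqrt{p(\varepsilon+N^{-1})}+p(\eta+N^{-1}). \tag{6.2}$$
We use this for $a_j=1$, for $a_j=\mathbf 1_{j\in S}$, and for $a_j=\bar q_j(t)$. In the last case we integrate in time by Minkowski's inequality.

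Take $p=C\log N$. By Markov's inequality and a union bound, the right-hand side of (6.2) controls these deviations on a net of mesh $\ell/N^2$, with probability at least $1-1/N$. The gradient bound extends the control to all $x$.

It remains to compute the expectations. In (b), we have $\mathbb E\bar q_j=0$ and $\mathbb P(j\in S)=\nu^\circ(I)$. In (c),
$$\mathbb E\sum_ja_jG_j=G*\zeta^\ell*\int a(\cdot,v)\,\nu^\circ(\cdot,dv),$$
and removing $\zeta^\ell$ costs $O(\ell)$. When $N\phi\le1$, we have $\ell\lesssim N^{-1/2}$ and $\sqrt\varepsilon\lesssim(N\phi)^{1/3}+N^{-1/2}$.

In both cases, (1.6) holds with a larger $K$, and $\omega+\eta$ obeys the stated bound. $\square$

### 6.4. Proof of Theorem 1.4

Set $D:=\varepsilon^{1/2}\log N$ and $\kappa:=\varepsilon^{1/8}\log N$. Since $\log N\simeq|\log\phi|$, the claimed error is $O(D\kappa)$. Define
$$Z_*(t):=\int_0^t(W-\bar u).$$

*Step 1. A good event.* We work on the event of Corollary 1.3(b) and impose two more conditions. Each fails with probability $O(1/N)$.

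First, in every block, the empirical distribution function of the $v_j^\circ$ is uniformly within $\kappa$ of that of $\nu^\circ$. By the Dvoretzky–Kiefer–Wolfowitz inequality, this fails in a given block with probability at most $2e^{-2n^3\kappa^2}$.

Second, $\int_0^T|\bar y(x)-\bar y(x')|\lesssim D\kappa$ for $x,x'$ in the same block. This follows as in (6.2), because the Fourier series of $G_{\rm per}$ gives
$$\sum_j(G_j(x)-G_j(x'))^2\lesssim\varepsilon|x-x'|.$$

Since $W-\bar u=W-\bar W+\bar y$, Proposition 5.2 shows that $|Z_*|\lesssim D$ and that the oscillation of $Z_*(t)$ on each block is $O(D\kappa)$. Integrating (3.3) in time gives
$$\int_0^t(\beta_j-\bar u)=Z_*(t,x_j)+O(\eta),\qquad\Delta Z_*=\tfrac13\sum_j(v_j-v_j^\circ)\zeta_j+O(\phi). \tag{6.3}$$

*Step 2. Linearization for one particle.* Suppose that $v_j(t),\bar v_j(t)>0$, drop the index, and set $\bar r=\bar v^{1/3}$. On $[0,t]$,
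$$|r-\bar r|\lesssim D^{1/3},\qquad\Big|r-\bar r-\frac{v-\bar v}{3\bar r^2}\Big|\lesssim\min\Big(\frac D{\bar r^2},\frac{D^2}{\bar r^5}\Big).$$
By (5.2), the last expression has time integral $O(D^{4/3})$. Since $\int|\beta-\bar u|\lesssim D$, we obtain
$$\frac d{ds}(v-\bar v)=\frac{\bar u}{\bar r^2}(v-\bar v)+3\bar r(\beta-\bar u)$$
up to an error $O(D^{4/3})$ in $L^1(0,t)$. Apply Duhamel's formula and integrate by parts, using $\dot{\bar r}=\bar u/\bar r-\bar r^{-2}$ and (6.3). This yields
$$v_j(t)-\bar v_j(t)=3\mathcal A_{v_j^\circ}Z_*(t,x_j)+O(D^{4/3}+\eta). \tag{6.4}$$
The error is $O(D\kappa)$.

Formula (6.4) is trivial when both volumes vanish. If exactly one vanishes, it holds with error $O(D)$. In that case Proposition 5.2 gives $0<\bar v_j((t-CD)_+)\lesssim D$. Since $\partial_v\mathsf v_t\ge1$ before extinction, such $v_j^\circ$ lie in an interval of length $O(D)$. As $\nu^\circ$ has a bounded density, they make up a fraction $O(\kappa)$ of each block.

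*Step 3. Averaging.* As functions of $v$, the coefficients $r_t$ and $k_v(t,s)$ vanish below a threshold and are monotone above it. By (5.2), their total variations are $O(1)$ and $O((t-s)^{-2/3})$ respectively. Steps 1 and 2 then show that the function
$$\tfrac13\sum_j(v_j-\bar v_j)\zeta_j-\bar{\mathcal A}Z_*$$
is $O(D)$ and has block averages $O(D\kappa)$. By (6.1), (6.3) and (1.10),
$$|G*(-\Delta+\bar{\mathcal A})(Z_*-Z)|\lesssim D\kappa. \tag{6.5}$$

*Step 4. The linear equation.* The operator $\bar{\mathcal A}$ is multiplication by $\mu(t):=\int\mathsf v_t^{1/3}d\nu^\circ\simeq1$, plus a Volterra operator with kernel $O((t-s)^{-2/3})$. We also have
$$(\mu-\Delta)^{-1}=\big(1+(1-\mu)(\mu-\Delta)^{-1}\big)G*.$$
The weighted norm used for Proposition 5.2 therefore shows that (1.10) is uniquely solvable and that
$$\sup_{t,x}|Y|\simeq\sup_{t,x}|G*(-\Delta+\bar{\mathcal A})Y|. \tag{6.6}$$
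The same estimate holds for functions with values in $L^2(\mathbb P)$. Combining (6.4), (6.5) and (6.6) proves the expansion.

The variables $\bar v_j(t)-v_j^\circ$ are independent, and they are centered by conservation of volume. Their variance is positive for $t>0$, since $\partial_v\mathsf v_t>1$ on the survivors. Moreover $\sum_jG_j^2\simeq\varepsilon$ for $L\ge1$. Thus (6.6) gives $\sup\operatorname{Var}Z\simeq\varepsilon=\phi^{1/2}$.

Finally, (6.6) shows that $\mathcal A_vZ(t,x)$ is a sum of independent centered variables $\xi_j$ with $|\xi_j|\lesssim\sup G_j\lesssim\phi^{1/3}$. By the $L^1$ Berry–Esseen theorem, its Wasserstein distance to the Gaussian with the same variance is at most
$$C\,\frac{\sum_j\mathbb E|\xi_j|^3}{\sum_j\mathbb E\xi_j^2}\lesssim\phi^{1/3}.\qquad\square$$
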